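\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{example}[theorem]{\bf Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}

\title[A spectral phase transition]{A spectral phase transition for \\ substitution tilings with dense tile orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-similar tilings of $\R^d$, $d\ge3$, whose substitution rule is obtained from a periodic subdivision by rotating small islands of tiles, in the manner of the quaquaversal tiling. We determine the spectral type of the translation action, and hence of the diffraction, for a typical rule with large substitution factor. It is governed by the expected number $\gamma$ of meetings of two independent random walks on the tile orientations. The spectrum is purely absolutely continuous if $\gamma<d$ and purely singular continuous if $\gamma>d$. In the second case it is carried by spheres whose radii form a set of Hausdorff dimension close to $d/\gamma$. For tilings by the Conway--Radin prism, the transition occurs when the proportion of rotated islands passes $0.3721\ldots$
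\end{abstract}

\maketitle

\section{Statistically Round Tilings and their Spectrum}\label{sec1}

A tiling of Euclidean space can be deterministic and still have no preferred direction. The standard examples are the pinwheel tiling \cite{Ra} and the quaquaversal tiling \cite{CR}. Both come from a primitive substitution $\sigma$ which has finite local complexity (FLC) with respect to Euclidean motions and dense tile orientations (DTO). Frettl\"oh and Richard \cite{FR} proved that such tilings are linearly wiggle--repetitive, and deduced that the translation action on the tiling space $X_\sigma$ is minimal and uniquely ergodic. Every $\varphi\in L^2(X_\sigma)$ then has a \emph{spectral measure} $\rho_\varphi$, given by
\begin{displaymath}
\int_{X_\sigma}\varphi(\mathcal T-y)\,\overline{\varphi(\mathcal T)}\dd\mathcal T=\int_{\R^d}e^{2\pi i k\cdot y}\dd\rho_\varphi(k).
\end{displaymath}
These measures control the diffraction of every Delone set derived from the tiling \cite{BL}. Rotational symmetry excludes Bragg peaks away from the origin \cite{MPS,F08}. It does not tell whether the remaining spectrum is singular, as for a crystalline powder, or absolutely continuous, as for an amorphous solid.

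Let us recall what is known about this question. For the pinwheel tiling it is studied in \cite{BFG,GD} and appears in the problem list \cite{AD}. For the quaquaversal tiling, the speed at which the orientations equidistribute is analysed in \cite{DSV}. Korfanty and Strungaru \cite{KS} recently showed that all these systems are strongly mixing, a property which is compatible with either spectral type. Much more is known when there are finitely many orientations. There an absolutely continuous component is exceptional. It requires a special eigenvalue of the substitution matrix \cite{BS} or a special value of a Lyapunov exponent \cite{BGM}, and the familiar examples rest on Hadamard matrices \cite{Fr}.

We show that the picture is different for dense orientations in dimension $d\ge3$. Both spectral types are typical, and a sharp threshold separates them. Conway and Radin obtained their rule by subdividing an inflated prism in the obvious way and then rotating two small clusters. We use a large substitution factor $q$ and rotate many clusters, with rotations drawn from a distribution $\mu$. The rule is drawn once and then iterated, so that the result is an ordinary self-similar tiling. Let $\gamma$ be the expected number of times at which two independent $\mu$-walks with a common starting point are at the same place, counting time zero. Our main result, Theorem~\ref{thm:main}, states that with high probability the spectrum is purely absolutely continuous if $\gamma<d$, and purely singular continuous if $\gamma>d$. It also gives the dimension of the spectrum in the singular phase. Theorem~\ref{thm:prism} locates the transition for tilings by the Conway--Radin prism. The results are asymptotic in $q$. They do not decide the original quaquaversal rule, which has $q=2$, and they do not apply in the plane.

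The mechanism is as follows. We split the substitution into its expectation, which is essentially periodic and diffracts into few frequencies, and a fluctuation, which diffracts into about $q^d$ frequencies. In the $n$-th power, almost all of the intensity comes from products in which a fraction $1/\gamma$ of the factors are fluctuations. A large supertile therefore diffracts into a set of dimension $d/\gamma$, and the spectrum is the radial projection of that set. The threshold is the point at which this dimension equals one.

Several ingredients have precedents. A meeting of the two walks is a coincidence in the sense of Dekking \cite{De}, and our second moment computation resembles that for directed polymers \cite{Bo}. Projections are treated by Kaufman's averaging over directions \cite{Ka}, after removal of a small bad part as in \cite{GIOW}. That dense rotations eliminate exceptional directions is a principle from \cite{HS}. A spectral gap for rotations was used to prove absolute continuity of self-similar measures in \cite{LV}.

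The substitutions are constructed in the next section, which ends with the statement of the main theorem. Section~\ref{sec:prof} expresses spectral measures through an operator on periodic functions, and Section~\ref{sec:ren} finds the dominant terms in its powers. Section~\ref{sec:sing} bounds the dimension from above. Section~\ref{sec:ac} treats the radial projection and completes the proof. Quaquaversal tilings are discussed in the last section.

\section{Substitutions with Rotated Islands}\label{sec:subs}

Fix $d\ge3$, a lattice $\Lambda\subset\R^d$ and a finite group $K\subset O(d)$ preserving $\Lambda$. Fix also a finite $K$-invariant set of linear forms which are integer-valued on $\Lambda$ and span the dual space. The hyperplanes on which one of these forms is an integer cut $\R^d$ into convex polytopes, called \emph{cells}. We assume that $\Lambda\rtimes K$ permutes the cells freely, and we take representatives $S_1,\ldots,S_M$ of the orbits as prototiles. For $q\in\N$, each $qS_i$ is a union of cells. Tiles are marked, i.e., a tile remembers its type and the motion which carries the prototile onto it.

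A \emph{frame} is a coset $v=gK\in O(d)/K$, and we write $o=K$. A frame carries the lattice $\Lambda_v=g\Lambda$ and the periodic tiling
\begin{displaymath}
\mathcal C_v:=\{g(z+S_i)\,|\,g\in v,\ z\in\Lambda,\ 1\le i\le M\}.
\end{displaymath}
Let $\mu$ be a finitely supported, $K$-invariant probability measure on frames with $\mu(o)>0$. Let $F\subset O(d)$ be the union of the cosets in its support, and let $G$ be the group generated by $F$. The \emph{$\mu$-walk} $(X_n)$ starts in $o$ and steps from $gK$ to $gv$ with probability $\mu(v)$. We put
\begin{equation}\label{eq:gamma}
r_n:=\sum_v\mathrm{Prob}(X_n=v)^2,\qquad \gamma:=\sum_{n\ge0}r_n,\qquad \theta:=1/\gamma .
\end{equation}

\begin{definition}\label{def:adm}
The measure $\mu$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[i)] For every $v\in\supp(\mu)$ there is a parallelepiped $D_v$, spanned by a basis of a sublattice $\Lambda'_v$ of $\Lambda\cap\Lambda_v$, which is a union of tiles of $\mathcal C_o$ and also a union of tiles of $\mathcal C_v$.
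\item[ii)] The closure of $G$ is $H:=SO(d)K$, and the transition operator of the $\mu$-walk has norm $\varrho<1$ on the functions of mean zero in $L^2(H/K)$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem:gap}
For $d\ne4$, a symmetric probability measure on $SO(d)$ whose support consists of algebraic matrices and generates a dense subgroup acts with norm less than one on functions of mean zero. This is due to Bourgain and Gamburd \cite{BG} for $d=3$ and to Benoist and de~Saxc\'e \cite[Thm~1.2]{BdS} in general. Apply it to $\check\mu^+*\mu^+$, where $\mu^+$ is the lift of $\mu$ to $F\cap SO(d)$, a set which contains the identity. It follows that the bound $\varrho<1$ in ii) is automatic if $d\ne4$, the closure of $G$ is $H$, and $F$ consists of algebraic matrices.
\end{remark}

\begin{example}
Let $d\neq4$, $\Lambda=\Z^d$ and $K=\{1\}$. Let $F\ni1$ be any finite set of rational rotations generating a dense subgroup, with common denominator $a$. Use the forms $x\mapsto a\,x\cdot Re_i$ for $R\in F$, and take $D_R=R[0,a]^d$. Then every $\mu$ with support $F$ is admissible.
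\end{example}

From now on $\mu$ is admissible. Fix $a\in\N$ such that $aR^{\pm1}\Lambda\subseteq\Lambda$ for all $R\in F$. The \emph{block size} $b$ and the substitution factor $q$ will always be multiples of $a$.

For $v\in\supp(\mu)$ we define a patch $\mathcal B_v$ with support $bD_o$. Its \emph{island} is the union of those $\Lambda'_v$-translates of $D_v$ which lie in the interior of $bD_o$. We take $b$ so large that all islands are non-empty. The patch $\mathcal B_v$ agrees with $\mathcal C_v$ on the island and with $\mathcal C_o$ elsewhere. A \emph{block} is a set $t+bD_o$, with $t\in b\Lambda'_o$, which is contained in some $qS_i$.

Give each block a label $v$, independently and with distribution $\mu$. Let $\sigma(S_i)$ be the patch with support $qS_i$ which agrees with $t+\mathcal B_v$ on each block $t+bD_o$ of label $v$, and with $\mathcal C_o$ outside the blocks. This defines a substitution $\sigma$. Since $a\Lambda\subseteq\Lambda_v$, every tile of $\sigma(g(z+S_i))$ has the form $gR(z'+S_j)$ with $R\in F$ and $z'\in\Lambda$. We call $\sigma$ \emph{complete} if every label occurs in every $qS_i$. This has probability tending to one as $q\to\infty$.

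\begin{lemma}
A complete $\sigma$ is primitive, has FLC w.r.t.~$\R^d\rtimes H$, and has DTO in $H$. The system $(X_\sigma,\R^d)$ is minimal and uniquely ergodic.
\end{lemma}

\begin{proof}
Each $\sigma(S_i)$ contains a translate of $RS_j$ for all $R\in F$ and all $j$. This gives primitivity, and also DTO, as the semigroup generated by $F$ is dense in $H$. The tiles of $\sigma(S_i)$ which meet the boundary of $qS_i$ have frame $o$. Hence two touching tiles of a supertile have the same frames as their ancestors just below the last common one. Their relative orientation thus lies in $F^{-1}F$, and their relative translation in a bounded subset of $a^{-2}\Lambda$. This gives FLC. The marks can be encoded by small asymmetric point sets inside the prototiles, so the last claim follows from \cite[Thm~6.3]{FR}.
\end{proof}

For $Z\subseteq[0,\infty)$ let $\mathbb S(Z):=\{k\in\R^d\,|\,|k|\in Z\}$. We write $\dim$ for Hausdorff dimension.

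\begin{theorem}\label{thm:main}
Let $\mu$ be admissible and let $\eps>0$. For every sufficiently large $b$, the following hold with probability tending to one as $q\to\infty$, simultaneously for all $\varphi\in L^2(X_\sigma)$ of mean zero.
\begin{itemize}
\item[i)] If $\gamma<d$, then $\rho_\varphi$ is absolutely continuous.
\item[ii)] If $\gamma\ge d$, then $\rho_\varphi$ is concentrated on $\mathbb S(Z_\sigma)$, for a Borel set $Z_\sigma$ with $\dim Z_\sigma\le d/\gamma+\eps$. Moreover, $\rho_\varphi(\mathbb S(Z))=0$ for every Borel set $Z$ with $\dim Z<d/\gamma-\eps$.
\end{itemize}
In particular, the spectrum is purely singular continuous, apart from the constant functions, if $\gamma>d$ and $\eps$ is small.
\end{theorem}

\begin{remark}
Decorate the prototiles by finitely many interior points. The diffraction measure of the resulting Delone sets, multiplied by $|\widehat\chi|^2$ for a test function $\chi$, is a spectral measure \cite{BL}. So the theorem describes the diffraction away from the origin as well. It also applies to the unmarked tilings, which form a factor of $X_\sigma$.
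\end{remark}

\section{Profiles and Spectral Measures}\label{sec:prof}

The group $G$ acts on functions on $\R^d\times H$ by
\begin{displaymath}
(\pi(g)f)(x,h):=f(g^{-1}x,hg).
\end{displaymath}
This action is unitary on the functions which are periodic in $x$ under some finite index sublattice of $\Lambda$, equipped with the mean square norm. A \emph{profile} is a $\Lambda$-periodic, $K$-invariant function $f$ of finite norm. It can be prescribed freely on the sets $S_i\times H$. For a frame $v=gK$ we write $\pi(v)f:=\pi(g)f$. Integrals over $\R^d/\Lambda$ are normalised.

For $x\in S_i$ let $\xi(x)$ be the frame of the tile of $\sigma(S_i)$ which contains $qx$. Extend $\xi$ to almost all of $\R^d$ by $\xi(\kappa(x+z))=\kappa\xi(x)$ for $\kappa\in K$ and $z\in\Lambda$. With $\chi_v$ the indicator function of $\{\xi=v\}$, the substitution acts on profiles by
\begin{displaymath}
(Uf)(x,h):=\sum_v\chi_v(x)\,(\pi(v)f)(qx,h).
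\end{displaymath}
Let $P_*$ be the transition operator of the walk with step distribution $\mu_*(v):=\int\chi_v$.

\begin{lemma}\label{lem:iso}
The operator $U$ is an isometry, and $\int Uf(x,\cdot)\dd x=P_*\int f(x,\cdot)\dd x$. In particular $U$ preserves the mean. Each tile type occurs exactly $q^d$ times in $\sigma(S_1)\cup\ldots\cup\sigma(S_M)$.
\end{lemma}

\begin{proof}
For $v\ne o$, the set $q\{\xi=v\}$ is, modulo $q\Lambda$, a disjoint union of fundamental domains of sublattices of $\Lambda\cap\Lambda_v$. Hence $\int\chi_v(x)\Phi(qx)\dd x$ equals $\mu_*(v)$ times the mean of $\Phi$, whenever $\Phi$ is periodic under $\Lambda_v$ or under $\Lambda$. By taking complements, the same holds for $v=o$. This proves the claims on $U$. For the last claim let $f$ be the indicator function of the cells of one type.
\end{proof}

In the rest of this section $\sigma$ is complete and $f$ is a bounded profile. The sign $\lesssim$ indicates an inequality up to a constant, and $c$ denotes positive constants. These may depend on $\sigma$, $f$, $\eps$ and a frequency cutoff $Q$, but never on the order of a supertile.

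For a tile $A=g(z+S_i)$ define functions on $\R^d$ with values in $L^2(H)$ by
\begin{displaymath}
u[f,A](y):=1_A(y)\,(\pi(g)f)(y,\cdot),\qquad u_{n,A}(y):=u[U^nf,A](q^{-n}y).
\end{displaymath}
By the definition of $U$ we have
\begin{equation}\label{eq:rec}
u_{n,A}=\sum_{A'\in\sigma^{n-j}(A)}u_{j,A'}\qquad(0\le j\le n).
\end{equation}
Let $\nu_n$ be the image of the measure $q^{-dn}\sum_i\|\widehat u_{n,S_i}(k)\|^2\dd k$ under $k\mapsto|k|$. It is absolutely continuous, and its total mass does not depend on $n$.

Put $\psi(y):=(1+|y|)^{-10d}$. We will often use that, for a function or measure $u$ supported in a ball of radius $T$,
\begin{equation}\label{eq:bl}
\|\widehat u(k)\|^j\le C_d\,T^d\int\|\widehat u(k')\|^j\,\psi(T(k-k'))\dd k'\qquad(j=1,2).
\end{equation}
This follows on multiplying $u$ by a smooth cutoff which equals one on the ball.

\begin{lemma}\label{lem:loc}
Let $\Phi$ be a function on $\R^d$ with $|\Phi|\le1$ and Lipschitz constant $\lambda$. Then for $j\le n$
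\begin{displaymath}
\Big|\int\Phi\,\|\widehat u_{n,S_i}\|^2-\sum_{A\in\sigma^{n-j}(S_i)}\int\Phi\,\|\widehat u_{j,A}\|^2\Big|\lesssim q^{dn}(\lambda q^{-j})^{1/3}.
\end{displaymath}
The measures $\nu_n$ converge weakly to a measure $\nu=\nu^f$, and for functions $\Phi$ on $[0,\infty)$ with the same bounds
\begin{equation}\label{eq:conv}
|\nu(\Phi)-\nu_j(\Phi)|\lesssim(\lambda q^{-j})^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Convolve $\Phi$ with a probability density whose Fourier transform is supported in the ball of radius $T$, chosen so that $\Phi$ changes by $O(\lambda/T)$. Next set each $u_{j,A}$ to zero within distance $T$ of the boundary of $q^jA$. This changes both terms by $O(q^{dn}(Tq^{-j})^{1/2})$. Now all cross terms arising from \eqref{eq:rec} vanish. The choice $T=\lambda^{2/3}q^{j/3}$ gives the first claim. For radial $\Phi$, the integral belonging to $A$ depends only on the type of $A$. Summing over $i$ and using Lemma~\ref{lem:iso}, we obtain the same bound for $|\nu_n(\Phi)-\nu_j(\Phi)|$ as in \eqref{eq:conv}. The remaining claims follow.
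\end{proof}

\begin{proposition}\label{prop:red}
Let $Z\subseteq(0,\infty)$ be a Borel set such that $\nu^f(q^jZ)=0$ for all $j\in\N$ and all bounded profiles $f$ of mean zero. Then $\rho_\varphi(\mathbb S(Z))=0$ for every $\varphi\in L^2(X_\sigma)$.
\end{proposition}

\begin{proof}
By density we may assume that $\varphi$ is continuous and depends only on the tiles within some distance $r$ of the origin. Fix $j$. For $x\in S_i$ put $f(x,h)=\varphi(h(\sigma^j(S_i)-q^jx))$ if $q^jx$ has distance more than $r$ from the boundary of $q^jS_i$, and $f(x,h)=0$ otherwise. If $\mathcal T\in X_\sigma$ contains $\sigma^{n+j}(S_i)$, then \eqref{eq:rec} shows that
\begin{displaymath}
u_{n,S_i}(y)(h)=1_{q^nS_i}(y)\,\varphi(h(\mathcal T-q^jy))
\end{displaymath}
outside a set of volume $O(q^{dn-j})$. Replacing the left side by the right side changes $\nu_n$ by $O(q^{-j/2})$ in total variation, uniformly in $n$ and $j$. By unique ergodicity the modified measures converge weakly to $\sum_i\vol(S_i)$ times the image of $\rho_\varphi$ under $k\mapsto q^j|k|$. The measure belonging to a constant profile is concentrated at zero, so subtracting the mean from $f$ does not change $\nu^f$ on $(0,\infty)$. Hence $\rho_\varphi(\mathbb S(Z))=O(q^{-j/2})$, and $j$ was arbitrary.
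\end{proof}

The next lemma says that a supertile diffracts equally into all directions, with an exponentially small error.

\begin{lemma}\label{lem:dir}
Let $\phi=u[U^nf,gS_i]$ and $Q>1$. For every function $V\ge0$ on the unit sphere,
\begin{displaymath}
\int_{q^n/Q\le|k|\le Qq^n}\|\widehat\phi(k)\|^2\,V(k/|k|)\dd k\lesssim\int V(\omega)\dd\omega+e^{-cn}\big(\|V\|_\infty+\mathrm{Lip}(V)\big).
\end{displaymath}
\end{lemma}

\begin{proof}
We may assume $g=1$ and $\|V\|_\infty+\mathrm{Lip}(V)=1$. Fix a unit vector $\omega$ and put $\Phi(h)=\sum_{\kappa\in K}V(h\kappa\omega)$. As $\sigma$ is complete, $\mu_*$ dominates a positive multiple of $\mu$, so $P_*$ has norm less than one on functions of mean zero. Also, $P_*$ does not increase Lipschitz constants. Hence $P_*^m\Phi$ converges to the mean of $\Phi$ uniformly, at an exponential rate. Writing $g_A$ for the orientation of $A$, we get from Lemma~\ref{lem:iso}
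\begin{equation}\label{eq:equi}
q^{-dm}\sum_{A\in\sigma^m(S_i)}V(g_A\omega)\lesssim\int U^m\Phi(x,1)\dd x=P_*^m\Phi(1)\lesssim\int V+e^{-cm}.
\end{equation}
Now rescale by $q^n$, and apply Lemma~\ref{lem:loc} with $j=\lfloor n/2\rfloor$ to the product of $V(k/|k|)$ and a smooth radial cutoff. For $A$ of type $i'$ we have $\|\widehat u_{j,A}(g_Ak)\|=\|\widehat u_{j,S_{i'}}(k)\|$. So the sum over $A$ is estimated by \eqref{eq:equi} with $m=n-j$.
\end{proof}

\section{Fluctuations and Renewals}\label{sec:ren}

Let $U_0:=\E\,U$ be the expectation over the labels, and let $U_1:=U-U_0$. By Lemma~\ref{lem:iso} both operators are bounded and preserve the space of profiles of mean zero. \emph{All operator norms refer to this space.} For a word $w\in\{0,1\}^n$ put $U_w:=U_{w_1}\cdots U_{w_n}$, and let $|w|$ be the number of ones in $w$. Then $U^n=\sum_wU_w$.

\begin{proposition}\label{prop:ren}
Let $\eps>0$. For every sufficiently large $b$, with probability tending to one as $q\to\infty$,
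\begin{displaymath}
\Big\|\sum_{w\in\{0,1\}^n,\ ||w|-\theta n|>\eps n}U_w\Big\|\lesssim e^{-cn}\qquad(n\in\N).
\end{displaymath}
\end{proposition}

We will compare $(U_0+\zeta U_1)^n$, for $\zeta\in\mathbb C$, with a model in which all choices are independent. For a $K$-invariant vector $f$ in a unitary representation $\pi$ of $G$ and a finitely supported function $Y$ on frames, write $\pi(Y)f=\sum_vY(v)\pi(v)f$. Put $Pf:=\pi(\mu)f$, which is again $K$-invariant. For $\delta_o\in\ell^2(G/K)$ we have $\|P^n\delta_o\|^2=r_n$.

\begin{lemma}\label{lem:gap}
We have $r_n\le\varrho^{2n}$, and $\|P^nf\|\le\varrho^n\|f\|$ for every profile $f$ of mean zero.
\end{lemma}

\begin{proof}
Lift $\mu$ to a $K$-biinvariant measure on $G$. By Definition~\ref{def:adm} ii) and the Peter--Weyl theorem, it acts with norm at most $\varrho$ on the functions of mean zero on any homogeneous space $N$ of $H$. If $N$ has positive dimension, the same bound holds on $\ell^2(N)$ with the counting measure. Indeed, replace each point in the support of a finitely supported function by a small ball, for an invariant metric. After normalisation this preserves the two norms in question, while the mean tends to zero with the radius. The choice $N=H/K$ gives the first claim. For the second, expand $f$ in a Fourier series in $x$. The coefficient at frequency zero has mean zero on $H$. The other coefficients are permuted isometrically by $G$, and we apply the bound on spheres to their norms.
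\end{proof}

Choose a representative $g_v$ of each frame $v$, and let $\xi_{j,v}$ be independent random frames with distribution $\mu$. Define random functions on frames by
\begin{equation}\label{eq:Y}
Y_0:=\delta_o,\qquad Y_{j+1}:=\sum_vY_j(v)\;g_v\big(\mu+\zeta(\delta_{\xi_{j,v}}-\mu)\big).
\end{equation}
The power series $\Gamma(t):=\sum_{i\ge1}(r_{i-1}-r_i)t^i$ has non-negative coefficients, converges for $\varrho^2t<1$, and satisfies
\begin{displaymath}
\Gamma(1)=1,\qquad\Gamma'(1)=\gamma .
\end{displaymath}
It generates the waiting time between two fluctuations, as the following proof shows.

\begin{lemma}\label{lem:ideal}
Let $t>0$ with $\varrho^2t<1$, and let $|\zeta|^2=1/\Gamma(t)$. There is a constant $C_t$ such that $\E\|\pi(Y_n)f\|^2\le C_t\,t^{-n}\|f\|^2$ for all $n$ and all profiles $f$ of mean zero.
\end{lemma}

\begin{proof}
Put $y_j=\E\|Y_j\|_{\ell^2}^2$. The terms $\delta_{\xi_{j,v}}-\mu$ are centred and independent of each other and of $Y_j$. Hence, in every unitary representation,
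\begin{displaymath}
\E\|\pi(Y_{j+1})f\|^2=\E\|\pi(Y_j)Pf\|^2+|\zeta|^2y_j\big(\|f\|^2-\|Pf\|^2\big).
\end{displaymath}
Iteration gives
\begin{equation}\label{eq:renewal}
\E\|\pi(Y_n)f\|^2=\|P^nf\|^2+|\zeta|^2\sum_{i=1}^ny_{n-i}\big(\|P^{i-1}f\|^2-\|P^if\|^2\big).
\end{equation}
For $f=\delta_o$ this yields $y_nt^n\le r_nt^n+\max_{j<n}y_jt^j$, by the choice of $|\zeta|$. Thus $y_nt^n\le\sum_ir_it^i<\infty$. Insert this bound and Lemma~\ref{lem:gap} into \eqref{eq:renewal}.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $L\in\N$ and $\delta>0$. For every sufficiently large $b$, with probability tending to one as $q\to\infty$, all profiles $f$ and all $|\zeta|\le2$ satisfy
\begin{displaymath}
\|(U_0+\zeta U_1)^Lf\|^2\le\E\|\pi(Y_L)f\|^2+\delta\|f\|^2.
\end{displaymath}
\end{lemma}

\begin{proof}
Here the $O$-constants may depend on $L$, but not on $b$ or $q$. We have
\begin{displaymath}
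(U_0+\zeta U_1)^Lf(x,h)=\sum_vY(x,v)\,(\pi(v)f)(q^Lx,h),
\end{displaymath}
where $Y(x,\cdot)$ is obtained from $L$ steps of \eqref{eq:Y}, with $\xi_{j,v}$ replaced by $\xi(q^jg_v^{-1}x)$ and $\mu$ replaced by the distribution of that random frame. In particular $Y(x,v)=O(1)$. Only $O(1)$ maps $B=q^jg_v^{-1}$ occur, with $j<L$ and $v$ reachable in $j$ steps. They are measure preserving endomorphisms of $\R^d/\Lambda$.

Call a point \emph{inner} if it is equivalent under $\Lambda\rtimes K$ to some $x'\in S_i$ such that $qx'$ lies in a block, and lies in the island of that block whatever its label. At an inner point $\xi$ has distribution $\mu$, by $K$-invariance, and depends only on this label. Cut $\R^d/\Lambda$ into translates of a fundamental parallelepiped of $(a/q)^L\Lambda$, of diameter $O(q^{-L})$. Let $\Omega$ be the union of those translates whose images under all maps $B$ consist of inner points. The set $\Omega$ is not random. The images have diameter $O(1/q)$, so the complement of $\Omega$ has measure $O(1/b+b/q)$.

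On each parallelepiped in $\Omega$ the coefficients $Y(x,v)$ are constant, and all functions $(\pi(v)f)(q^Lx,h)$ are periodic under $(a/q)^L\Lambda$. Therefore
\begin{displaymath}
\|(U_0+\zeta U_1)^Lf\|^2=\sum_{v,v'}J_{v,v'}\langle\pi(v)f,\pi(v')f\rangle+O(1/b+b/q)\|f\|^2,
\end{displaymath}
where $J_{v,v'}=\int_\Omega Y(x,v)\overline{Y(x,v')}\dd x$.

If $B,B'$ belong to different pairs $(j,v)$, then $B-\kappa B'\ne0$ for all $\kappa\in K$. So some coordinate of $(B-\kappa B')x$ is uniformly distributed on the circle, and $Bx$, $B'x$ refer to the same block only on a set of measure $O(b/q)$. The same holds for $Bx$ and $B'x'$ with $x,x'$ independent, even if $B=B'$. Thus $Y(x,\cdot)$ and $Y(x',\cdot)$ are independent copies of $Y_L$ for all $(x,x')\in\Omega^2$ outside a set of measure $O(b/q)$. Consequently
\begin{displaymath}
\E\,\big|J_{v,v'}-\vol(\Omega)\,\E\,Y_L(v)\overline{Y_L(v')}\big|^2=O(b/q).
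\end{displaymath}
The same estimate holds for each of the finitely many coefficients of these polynomials in $\zeta$ and $\bar\zeta$. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ren}]
Let $t=e^{\lambda}$ and $|\zeta|^2=1/\Gamma(t)$, for two small values $\lambda=\pm\lambda_0$. Given $L$, the two previous lemmas yield $\|(U_0+\zeta U_1)^L\|^2\le2C_tt^{-L}$ for large $b$, with probability tending to one. Now $\log\Gamma(t)=\gamma\lambda+O(\lambda^2)$. Cauchy's estimate for the coefficient of $\zeta^l$ in $(U_0+\zeta U_1)^n$ gives
\begin{displaymath}
\Big\|\sum_{|w|=l}U_w\Big\|^2\lesssim\exp\Big(\lambda(\gamma l-n)+O(\lambda_0^2)\,n+\frac{\log(2C_t)}{L}\,n\Big).
\end{displaymath}
If $|l-\theta n|>\eps n$, then $\lambda(\gamma l-n)<-\lambda_0\gamma\eps n$ for one of the two signs. Choose first $\lambda_0$ small and then $L$ large, and sum over $l$.
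\end{proof}

\section{Exponential Sums and Singular Spectrum}\label{sec:sing}

We now collect what is needed from the randomness. All later arguments are deterministic. If $\alpha$ is a finite measure on a lattice, then $\widehat\alpha$ is periodic, and $\|\widehat\alpha\|_1$ denotes the mean of $|\widehat\alpha|$.

\begin{definition}\label{def:reg}
A complete $\sigma$ is \emph{$\eps$-regular} if $a^d\le q^\eps$ and if there are operators $V_m$ on profiles, $m\in\N$, with the following properties.
\begin{itemize}
\item[i)] $\|U^m-V_m\|\lesssim e^{-cm}$.
\item[ii)] For every profile $f$ and every tile $A=g_0(z_0+S_{i_0})$, the function $u[V_mf,A](q^{-m}\,\cdot)$ is a sum of at most $q^{\eps m}$ terms $\alpha*u[f,gS_j]$, with $g\in g_0F^m$. Each $\alpha$ is a measure with weights of modulus at most one on the points $x\in g\Lambda$ with $x+gS_j\subseteq q^mA$, and
\begin{displaymath}
\|\widehat\alpha\|_1\le q^{(d\theta/2+\eps)m},\qquad\|\widehat\alpha\|_\infty\le q^{(d-d\theta/2+\eps)m}.
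\end{displaymath}
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:reg}
Let $\eps>0$. For every sufficiently large $b$, the substitution $\sigma$ is $\eps$-regular with probability tending to one as $q\to\infty$.
\end{proposition}

\begin{proof}
Let $V_m$ be the sum of the $U_w$ with $||w|-\theta m|\le\eps m/d$. Then i) is Proposition~\ref{prop:ren}. Below, $C$ denotes constants which may depend on $b$, but not on $q$.

Consider one step first. For $R\in F$ and $z\in\Lambda$, let $\alpha_{iRj}(z)$ be one if $R(z+S_j)\in\sigma(S_i)$, and zero otherwise. Put $\alpha^0_{iRj}=\E\,\alpha_{iRj}$ and $\alpha^1_{iRj}=\alpha_{iRj}-\alpha^0_{iRj}$. We claim that, with probability tending to one,
\begin{equation}\label{eq:onestep}
\|\widehat\alpha^{\,0}_{iRj}\|_\infty\le Cq^d,\qquad\|\widehat\alpha^{\,0}_{iRj}\|_1\le(\log q)^C,\qquad\|\widehat\alpha^{\,1}_{iRj}\|_\infty\le q^{d/2}\log q.
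\end{equation}
The first bound is trivial. For the second, note that $\alpha^0_{iRj}$ is a combination of at most $C$ indicator functions, with bounded coefficients. Each of them describes a coset of a sublattice, cut out by at most $C$ conditions which confine an integer-valued linear form to an interval of length at most $Cq$. The indicator function of a coset is the Fourier transform of a measure of norm one on the dual torus. That of an interval condition is the transform of a measure of norm at most $C\log q$, given by a Dirichlet kernel. These norms are submultiplicative, which gives the second bound. Finally, $\widehat\alpha^{\,1}_{iRj}(k)$ is a sum of at most $Cq^d$ independent centred terms bounded by $C$, one for each block, and its Lipschitz constant is at most $Cq^{d+1}$. The third bound follows from Hoeffding's inequality on a net of polynomial size, as in \cite{SZ}.

Next fix a word $w$ of length $m$. By induction, $u[U_wf,A](q^{-m}\,\cdot)$ is the sum of $\alpha*u[f,g_mS_{i_m}]$ over all sequences $(R_1,i_1,\ldots,R_m,i_m)$, where $g_l=g_0R_1\cdots R_l$ and
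\begin{displaymath}
\widehat\alpha(k)=e^{-2\pi iq^mk\cdot g_0z_0}\prod_{l=1}^m\widehat\alpha^{\,w_l}_{i_{l-1}R_li_l}\big(q^{m-l}g_l^{-1}k\big).
\end{displaymath}
Each atom of $\alpha$ comes from exactly one chain of nested tiles. Hence support and weights are as required. Over all words there are at most $(2M|F|)^m$ terms.

Clearly $\|\widehat\alpha\|_\infty$ is at most the product of the supremum norms of the factors. For the mean, use the variable $k'=g_m^{-1}k$ on the dual torus $\R^d/\Lambda^*$. The first $m-1$ factors depend only on $qR_mk'$. The fibres of this endomorphism are cosets of $q^{-1}R_m^{-1}\Lambda^*$. By \eqref{eq:bl}, the average of the modulus of the last factor over any fibre is at most $C$ times its mean. By induction, $\|\widehat\alpha\|_1$ is at most $C^m$ times the product of the means. So \eqref{eq:onestep} gives
\begin{displaymath}
\|\widehat\alpha\|_1\le(\log q)^{Cm}q^{d|w|/2},\qquad\|\widehat\alpha\|_\infty\le(\log q)^{Cm}q^{dm-d|w|/2},
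\end{displaymath}
and ii) follows for large $q$.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $\sigma$ be $\eps$-regular, with $\eps<1$, and let $f$ be a bounded profile of mean zero. Then $\nu^f$ is concentrated on a set of dimension at most $(d\theta+5\eps)/(1-\eps)$.
\end{proposition}

\begin{proof}
Fix $Q$ and $i$, and put $u=u[V_nf,S_i](q^{-n}\,\cdot)$. Then $\|u-u_{n,S_i}\|_2\lesssim q^{dn/2}e^{-cn}$. By Definition~\ref{def:reg} ii), the integral of $\|\widehat u\|$ over any unit ball is $\lesssim q^{(d\theta/2+2\eps)n}$. Let
\begin{displaymath}
E:=\{k\,|\,|k|\le Q+1,\ \|\widehat u(k)\|>q^{(d-d\theta/2-3\eps)n}\}.
\end{displaymath}
The integral of $q^{-dn}\|\widehat u\|^2$ over the rest of the ball $|k|\le Q+1$ is $\lesssim q^{-\eps n}$. Summing \eqref{eq:bl} over a $q^{-n}$-separated subset of $E$, we see that such a subset has $\lesssim q^{(d\theta+5\eps)n}$ points.

Let $Z_n$ be the $q^{-(1-\eps)n}$-neighbourhood of the set of all $|k|$ with $k\in E$, for all $i$. It is covered by $\lesssim q^{(d\theta+5\eps)n}$ intervals of length $q^{-(1-\eps)n}$. By \eqref{eq:conv} we have $\nu([0,Q]\setminus Z_n)\lesssim e^{-cn}$. So $\nu$-almost every point of $[0,Q]$ lies in all but finitely many $Z_n$, and such points form a set of the stated dimension.
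\end{proof}

\section{Radial Projections and Absolute Continuity}\label{sec:ac}

Call a Borel set $Z\subset\R$ \emph{$(\tau,n)$-sparse} if it fills a proportion at most $\tau\le1$ of every interval of length $q^{-n}$. In this section the constants in $O(\eps)$ depend on $d$ only.

\begin{proposition}\label{prop:key}
Let $\sigma$ be $\eps$-regular, with $\eps<1/4$. There is $s_0=d\theta-O(\eps)$ with the following property. For every bounded profile $f$ of mean zero and every $Q>1$ there is $\delta>0$ such that
\begin{displaymath}
|\nu_{n+m+1}-\nu_{n+m}|(Z)\lesssim e^{-cm}+\tau^{1/2}q^{(1-s_0)m/2}
\end{displaymath}
for all $m\le\delta n$ and all $(\tau,n)$-sparse sets $Z\subseteq[1/Q,Q]$.
\end{proposition}

\begin{remark}
The two indices have different roles. The top $m$ levels of a supertile produce a pattern of frequencies whose linear projections are well spread for most directions. The bottom $n$ levels make sure that the direction of the frequency is a typical one.
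\end{remark}

\begin{proof}
We may assume that $m$ is large. By \eqref{eq:rec} and Lemma~\ref{lem:iso}, the measure $\nu_{n+m+1}-\nu_{n+m}$ is the radial image of a finite sum of cross terms
\begin{displaymath}
q^{-d(n+m+1)}\langle\widehat u_{n+m,A}(k),\widehat u_{n+m,A'}(k)\rangle\dd k,\qquad A\ne A'\in\sigma(S_i).
\end{displaymath}
We fix one such pair.

\emph{Separating the two supertiles.} Put $m_1=\lceil\eps m\rceil$ and $m_2=m-m_1$. Write $u_{n+m,A}$ as the sum of $u_{n+m_2,D}$ over $D\in\sigma^{m_1}(A)$. Discard the $\lesssim q^{(d-1)m_1}$ tiles $D$ within distance one of the boundary of $q^{m_1}A$. In the other terms replace $U^{m_2}U^nf$ by $V_{m_2}U^nf$. The errors have disjoint supports, so their sum has norm $\lesssim q^{d(n+m)/2}e^{-cm}$. Do the same for $A'$. This changes the cross term by $\lesssim e^{-cm}$ in total variation.

Now shrink space by the factor $q^n$. By Definition~\ref{def:reg} ii), we are left with $\lesssim q^{O(\eps)m}$ measures of the form
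\begin{displaymath}
q^{-d(m+1)}\,\widehat\eta(k)\Psi(k)\dd k,\qquad\widehat\eta=\widehat\alpha\,\overline{\widehat\alpha'},\qquad\Psi=\langle\widehat\phi,\widehat\phi'\rangle,
\end{displaymath}
where $\phi,\phi'$ are as in Lemma~\ref{lem:dir}. Let $I(r)$ be the integral of $\widehat\eta\Psi$ over the sphere of radius $r$. It suffices to show
\begin{equation}\label{eq:goal}
\int_{q^nZ}|I(r)|\dd r\lesssim1+\tau^{1/2}q^{dm}q^{(1-d\theta+O(\eps))m/2}.
\end{equation}

\emph{Averaging over directions.} The measure $\eta$ lives on the points $x\in a^{-m-1}\Lambda$ with $q^{m_2}\le|x|\lesssim q^m$. It satisfies
\begin{displaymath}
\|\eta\|_{\ell^1}\lesssim q^{2dm},\qquad\|\eta\|_{\ell^2}^2\le\|\widehat\alpha\|_\infty^2\|\alpha'\|_{\ell^2}^2\lesssim q^{(3d-d\theta+O(\eps))m}.
\end{displaymath}
For a unit vector $\omega$ put
\begin{displaymath}
W(\omega):=\int_\R(|\eta|*\psi)(t\omega)^2\dd t .
\end{displaymath}
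In polar coordinates, $\int W=2\int(|\eta|*\psi)(y)^2|y|^{1-d}\dd y$. The ball $|y|\le q^{m_2}/2$ contributes $\lesssim1$, by the decay of $\psi$. Since $\||\eta|*\psi\|_2^2\lesssim a^{dm}\|\eta\|^2_{\ell^2}$ and $a^d\le q^\eps$, we get
\begin{equation}\label{eq:W}
\int W(\omega)\dd\omega\lesssim q^{(2d+1-d\theta+O(\eps))m}.
\end{equation}
The supremum norms and Lipschitz constants of $W$ and $\widehat\eta$ are $\lesssim q^{Cm}$, for some $C=C(d)$.

\emph{Replacing spheres by hyperplanes.} Let $\vartheta_l=\vartheta(\cdot-l)$, $l\in\Z^d$, be a smooth compactly supported partition of unity. Only those $l$ with $q^n/2Q\le|l|\le2Qq^n$ contribute to \eqref{eq:goal}. Put $\omega_l=l/|l|$ and
\begin{displaymath}
N_l:=\big((\|\widehat\phi\|^2+\|\widehat\phi'\|^2)*\psi\big)(l),\qquad\text{so that}\quad\sum_lN_l\lesssim1.
\end{displaymath}
As $\phi$ and $\phi'$ have uniformly bounded supports, the argument for \eqref{eq:bl} shows that each derivative of $\Psi\vartheta_l$ is $\lesssim N_l$. Hence the inverse Fourier transform of $\Psi\vartheta_l$ is $\lesssim N_l\psi$ in modulus.

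Let $I_l(r)$ be the integral of $\widehat\eta\Psi\vartheta_l$ over the hyperplane $k\cdot\omega_l=r$. On the support of $\vartheta_l$, this hyperplane is within $O(1/|l|)$ of the sphere of radius $r$. So $I_l(r)$ differs from the corresponding spherical integral by $\lesssim q^{Cm-n}N_l$, and both vanish unless $r=|l|+O(1)$. The inverse Fourier transform of $I_l$ is the restriction of that of $\widehat\eta\Psi\vartheta_l$ to the line $\R\omega_l$. Plancherel's theorem gives $\|I_l\|_2^2\lesssim N_l^2W(\omega_l)$. Using sparseness and the Cauchy--Schwarz inequality twice, we obtain
\begin{displaymath}
\int_{q^nZ}|I(r)|\dd r\lesssim q^{Cm-n}+\tau^{1/2}\Big(\sum_lN_lW(\omega_l)\Big)^{1/2}.
\end{displaymath}

\emph{Using the equidistribution of directions.} The sum of $\psi(k-l)W(\omega_l)$ over the relevant $l$ is $\lesssim W(k/|k|)+q^{Cm-n}$ if $q^n/4Q\le|k|\le4Qq^n$, and it is $\lesssim q^{Cm-n}$ otherwise. Therefore Lemma~\ref{lem:dir} gives
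\begin{displaymath}
\sum_lN_lW(\omega_l)\lesssim\int W(\omega)\dd\omega+q^{Cm}e^{-cn}.
\end{displaymath}
If $\delta$ is small, then $q^{Cm-n}$ and $q^{Cm}e^{-cn}$ are at most one. Now \eqref{eq:goal} follows from \eqref{eq:W}.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $\sigma$, $s_0$ and $f$ be as in Proposition~\ref{prop:key}.
\begin{itemize}
\item[i)] If $s_0>1$, then $\nu^f$ is absolutely continuous on $(0,\infty)$.
\item[ii)] If $s_0\le1$, then $\nu^f$ vanishes on Borel subsets of $(0,\infty)$ of dimension less than $s_0$.
\end{itemize}
\end{proposition}

\begin{proof}
i). Write $N=n+m$ with $m=\lfloor\delta N/(1+\delta)\rfloor$, and take $\tau=1$. Then $|\nu_{N+1}-\nu_N|([1/Q,Q])\lesssim e^{-cN}$. So the absolutely continuous measures $\nu_N$ converge in total variation on every compact subset of $(0,\infty)$.

ii). Fix $0<s<s_0$, and choose $\beta>0$ with $(1-s)(1-\beta)>\max\{1-s_0,\beta\}$. For large $n$ put $m=\lfloor\delta n\rfloor$, $m_0=\lceil\beta m\rceil$ and $n'=n+m-m_0$. Call a $q$-adic interval $J'$ of length $q^{-n'}$ \emph{heavy} if $\nu(J')>q^{-s(n'-n)}\nu(J)$, where $J\supseteq J'$ is the $q$-adic interval of length $q^{-n}$. Each $J$ contains fewer than $q^{s(n'-n)}$ heavy intervals. Let $Z_0$ be the union of the heavy intervals which meet $[2/Q,Q/2]$. Its $q^{-n'}$-neighbourhood $Z$ is $(\tau,n)$-sparse with $\tau\lesssim q^{-(1-s)(m-m_0)}$.

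The set $\mathbb S(Z)$ fills a proportion $\lesssim\tau q^{m_0}$ of every ball of radius $q^{-n-m_0}$. Hence $\nu_{n+m_0}(Z)\lesssim\tau q^{m_0}$ by \eqref{eq:bl}. From \eqref{eq:conv} and Proposition~\ref{prop:key} we get
\begin{displaymath}
\begin{split}
\nu(Z_0)&\lesssim q^{-m_0/3}+\nu_{n+m}(Z)\\
&\lesssim q^{-m_0/3}+\tau q^{m_0}+\sum_{j=m_0}^{m-1}\big(e^{-cj}+\tau^{1/2}q^{(1-s_0)j/2}\big).
\end{split}
\end{displaymath}
By the choice of $\beta$ this is exponentially small in $n$.

Apply this along the sequence $n_{i+1}=n_i'$. By the Borel--Cantelli lemma, $\nu$-almost every $r\in[2/Q,Q/2]$ lies in a heavy interval only finitely often. The $q$-adic interval of length $q^{-n_i}$ containing such an $r$ has measure $O(q^{-sn_i})$. Since $n_{i+1}\le(1+\delta)n_i$, the mass distribution principle shows that $\nu$ vanishes on subsets of $[2/Q,Q/2]$ of dimension less than $s/(1+\delta)$. We may take $\delta$ arbitrarily small, $s$ arbitrarily close to $s_0$, and $Q$ arbitrarily large.
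\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reg} we may assume that $\sigma$ is $\eps'$-regular, with $\eps'$ as small as we like. By ergodicity, $\rho_\varphi(\{0\})=0$ for $\varphi$ of mean zero.

i). Here $d\theta>1$, so we can arrange $s_0>1$. By Propositions~\ref{prop:lower} and \ref{prop:red}, the radial image of $\rho_\varphi$ is absolutely continuous. Hence so is the average of $\rho_\varphi$ over all rotations. We conclude as in \cite[Lemma~4.1]{KS}. If $E\subset\R^d$ is a null set, then $\rho_\varphi(hE)=0$ for almost all $h\in SO(d)$. This quantity is continuous in $h$, as rotations act continuously and unitarily on $L^2(X_\sigma)$. Thus $\rho_\varphi(E)=0$.

ii). The second claim follows from Propositions~\ref{prop:lower} and \ref{prop:red}. For the first, choose a countable dense set of bounded profiles of mean zero. Let $Z_\sigma$ be the union of the sets which Proposition~\ref{prop:upper} provides for them, together with their dilates by all integer powers of $q$. Since $f\mapsto\nu^f$ is continuous in total variation, every $\nu^f$ with $f$ of mean zero is concentrated on $Z_\sigma$. Apply Proposition~\ref{prop:red} to $(0,\infty)\setminus Z_\sigma$.

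Finally, $\mathbb S(Z_\sigma)$ is a null set if $d/\gamma+\eps<1$, and single spheres carry no mass if $\eps<d/\gamma$.
\end{proof}

\section{The Transition for Quaquaversal Tilings}\label{sec:prism}

The Conway--Radin prism $S$ is the product of $[0,1]$ with the triangle with vertices $(0,0)$, $(\sqrt3,0)$ and $(\sqrt3,1)$. We place the triangle in the first two coordinates. The reflections in the faces of $S$ generate a group $\Lambda\rtimes K$ with fundamental domain $S$. Here $\Lambda$ is spanned by $(2\sqrt3,0,0)$, $(\sqrt3,3,0)$ and $(0,0,2)$, and $K$ is the symmetry group of a hexagonal prism, of order $24$. We are thus in the setting of Section~\ref{sec:subs}, with a single prototile.

Let $R$ be the quarter turn about the first coordinate axis. The box $[0,2\sqrt3]\times[0,6]^2$ is spanned by vectors of $\Lambda\cap R\Lambda$, and it is a union of tiles of $\mathcal C_o$ and of $\mathcal C_{RK}$. The frame $RK$ has three images $v_1,v_2,v_3$ under $K$, one for each direction of the long leg of the triangle. For $0<p<1$ put
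\begin{displaymath}
\mu_p:=(1-p)\,\delta_o+\frac p3\,(\delta_{v_1}+\delta_{v_2}+\delta_{v_3}).
\end{displaymath}
The corresponding rule cuts $qS$ into $q^3$ copies of $S$ and gives a proportion $p$ of the islands a quarter turn. The group $G$ is $\{\pm1\}\times G(6,4)$, where $G(6,4)$ is generated by rotations of order six and four about perpendicular axes. The latter is the orientation group of the quaquaversal tiling \cite{CR}.

\begin{theorem}\label{thm:prism}
The measure $\mu_p$ is admissible, and
\begin{displaymath}
\gamma(p)=\frac1p+\frac{2}{2-p+\sqrt{p^2-36p+36}} .
\end{displaymath}
Let $p_c=0.3721\ldots$ be the root of $75p^3-126p^2+58p-8$ between $1/3$ and $1$. For fixed $p\ne p_c$ and every sufficiently large $b$, the following hold with probability tending to one as $q\to\infty$.
\begin{itemize}
\item[i)] If $p>p_c$, then $(X_\sigma,\R^3)$ has purely absolutely continuous spectrum on the functions of mean zero.
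\item[ii)] If $p<p_c$, then it has purely singular continuous spectrum on the functions of mean zero.
\end{itemize}
\end{theorem}

\begin{remark}
As $p$ runs from $0$ to $p_c$, the number $3/\gamma(p)$ takes every value between $0$ and $1$. By Theorem~\ref{thm:main} ii), the dimension of the set of radii which carries the spectrum can therefore be prescribed to any accuracy. All these tilings have the same tile and the same orientation group, and any two values of $p$ can be realised with the same substitution factor and substitution matrix. So these data do not determine the spectral type.
\end{remark}

\begin{proof}
The box above and its images under $K$ verify Definition~\ref{def:adm} i). The group $G(6,4)$ is dense in $SO(3)$ and consists of algebraic matrices, so Remark~\ref{rem:gap} gives ii).

By \cite{RS}, the group $G(6,4)$ is the free product of the dihedral groups of order $12$ and $8$, amalgamated over their common subgroup of order $4$. In its Bass--Serre tree the vertices of degree three are the frames in $G/K$, and the other vertices have degree two. Hence the $\mu_p$-walk is the simple random walk on the $3$-regular tree, with holding probability $1-p$. The spectral measure $\varsigma$ of the simple random walk is symmetric, and by \cite{Ke}
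\begin{displaymath}
\int\frac{\mathrm d\varsigma(x)}{z-x}=\frac4{z+\sqrt{9z^2-8}}\qquad(z\ge1).
\end{displaymath}
Since $r_n=\int(1-p+px)^{2n}\dd\varsigma(x)$, we get
\begin{displaymath}
\gamma(p)=\frac1{2p}\int\Big(\frac1{1-x}+\frac1{(2-p)/p+x}\Big)\dd\varsigma(x),
\end{displaymath}
which is the stated formula. The equation $\gamma(p)=3$ forces $p>1/3$ and, after removal of the square root, the stated cubic equation. The cubic changes sign on each of $]0,1/3[$, $]1/3,1[$ and $]1,\infty[$, so it has exactly one root between $1/3$ and $1$. Now $\gamma$ is continuous, tends to infinity as $p\to0$, and tends to $2$ as $p\to1$. Hence $\gamma(p)>3$ for $p<p_c$ and $\gamma(p)<3$ for $p>p_c$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
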